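\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\WF}{WF_A}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Scal}{Scal}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\Mi}{M_1^{\mathrm{int}}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}

\title[Minimal areas for a generic metric]{Areas of minimal submanifolds determine\\ a generic Riemannian metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the recovery of a Riemannian metric in dimension $n\ge3$ from the areas of its $k$-dimensional minimal submanifolds, $2\le k\le n-1$. The metric is known near the boundary, and the conormals of the submanifolds cover the cotangent bundle of the remaining region. No conformal class is fixed. We prove local stability for an open dense set of metrics and global uniqueness for a residual set.
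\end{abstract}

\maketitle

\section{Introduction}

Let $(M_1,g)$ be a compact connected Riemannian manifold with boundary, of dimension $n\ge3$, and let $2\le k\le n-1$. Suppose that each $\Gamma$ in an open set of closed $(k-1)$-dimensional submanifolds of $\partial M_1$ bounds a minimal submanifold $\Sigma_g(\Gamma)$, and set
\[
A_g(\Gamma)=\Vol_k\big(\Sigma_g(\Gamma),g\big).
\]
The generalized boundary rigidity problem asks whether $A_g$ determines $g$ up to a diffeomorphism. Since $\Sigma_g(\Gamma)$ is stationary, the derivative of $A_g$ in the direction of a symmetric $2$-tensor $f$ is $\frac12R_gf$, where
\begin{equation}\label{R}
R_gf(\Gamma)=\int_{\Sigma}\tr_{T\Sigma}f\,d\sigma,\qquad \Sigma=\Sigma_g(\Gamma).
\end{equation}
We show that the answer is positive for generic $g$, in every dimension and codimension, if $g$ is known in a collar of the boundary and every covector over the rest of $M_1$ is conormal to one of the submanifolds.

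The problem comes from holography, where areas of minimal surfaces compute Wilson loops \cite{Ma} and areas of minimal hypersurfaces compute entanglement entropies \cite{RT}; see Porrati and Rabadan \cite{PR}. One approach is to solve a Calder\'on problem for the Jacobi operator of each $\Sigma$. In this way Alexakis, Balehowsky and Nachman \cite{ABN} proved uniqueness for classes of three-dimensional balls foliated by area minimizing discs. Bao, Cao, Fischetti and Keeler \cite{BCFK} gave a physical argument for two-dimensional surfaces in higher dimensions, and the geometry of a single minimal surface is recovered in \cite{CLLT}. These works need no genericity, but they are restricted to $k=2$. A solution of the smooth anisotropic Calder\'on problem in higher dimensions is announced in \cite{OA}; it is not used here.

The work closest to ours is by Busch, Liimatainen, Salo and Tzou \cite{BLST}. They treat hypersurfaces in all dimensions, show that the scalar version of \eqref{R} satisfies the Bolker condition, and recover a conformal perturbation of an analytic metric with H\"older stability. Alvarez, Lefeuvre, Lowe and Smith \cite{ALLS} study area rigidity in a conformal class in dimension three, for a special family of surfaces, and leave the non-conformal case open. We recover the whole metric, we allow every $k\ge2$, and in the uniqueness theorem the two metrics need not be close. We do not prove uniqueness for all smooth metrics.

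We follow the scheme of Frigyik, Stefanov and Uhlmann \cite{FSU} for weighted ray transforms. A covering of the cotangent bundle by conormals makes the problem elliptic. In the analytic case an element of the kernel is then analytic and compactly supported, hence trivial, and the elliptic estimate carries injectivity to nearby smooth data. The gauge is treated in the spirit of \cite{CDS,SU1,SU2}.

Two further arguments are needed. First, for hypersurfaces the principal symbol of $R_g$ sees only the trace of $f$ on $\zeta^\perp$, so $R_g$ is far from elliptic, even modulo the gauge. We compare hypersurfaces with the same tangent plane and different second fundamental forms. The leading terms cancel, and the next term gives the missing trace-free part of $f$ (Lemma~\ref{l_ell}). Second, the scheme of \cite{FSU} is local in the metric. In section~\ref{s_glob} we apply the elliptic estimate to a competing metric, and use a category argument to show that its transform has the same canonical relation as $R_g$. That relation and the areas determine the metric.

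\section{Statement of the main results}

Let $M\subset\Mi$ be the compact domain obtained by removing a collar of $\partial M_1$. Fix a real analytic structure on $M_1$ in which $\partial M_1$ is analytic. Analytic metrics are understood to be analytic up to the boundary. Unless stated otherwise, metrics and submanifolds are smooth, and spaces of them carry the $C^\infty$ topology.

A compact connected embedded $k$-dimensional submanifold $\Sigma$ is \emph{admissible} for $g$ if it is minimal, it is transversal to $\partial M_1$, $\partial\Sigma=\Sigma\cap\partial M_1\ne\emptyset$, and no nonzero Jacobi field vanishes on $\partial\Sigma$. It need not be stable. By the implicit function theorem, see \cite{W}, for $(g',\Gamma')$ near $(g,\partial\Sigma)$ there is a unique submanifold near $\Sigma$ that is admissible for $g'$ and has boundary $\Gamma'$. We call this the \emph{branch} through $\Sigma$.

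Fix an open set $\cU$ of closed $(k-1)$-dimensional submanifolds of $\partial M_1$.

\begin{definition}
A \textbf{family} for $g$ is a continuous map that assigns to each $\Gamma\in\cU$ an admissible submanifold with boundary $\Gamma$. The family is \textbf{regular} if every $(x,\zeta)\in T^*M_1$ with $x\in M$ is conormal to one of its members.
\end{definition}

This is the condition of \cite{FSU}, except that nothing is assumed about conjugate points. Some such condition is necessary, since $g$ can be changed freely on an open set that the family misses.

For a vector field $v$, let $d_gv$ be half the Lie derivative of $g$ along $v$, and let $\delta_g$ be the formal adjoint of $d_g$. By the first variation formula, $R_gd_gv=0$ if $v$ has compact support in $\Mi$. If $f$ is a distribution supported in $M$, then $R_gf=0$ means that $R_gf$ vanishes on every ample chart, as defined in section~\ref{s_ch}. For continuous $f$ this is the same as vanishing on $\cU$. We call $R_g$ \emph{s-injective} if every $f\in L^2$ supported in $M$ with $R_gf=0$ equals $d_gv$ for some $v\in H^1$ supported in $M$.

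\begin{theorem}\label{t_an}
Let $g$ be an analytic metric with a regular family. Assume either that $\partial M_1$ is connected and $\pi_1(\partial M_1)\to\pi_1(M_1)$ is onto, or that $g$ has no nonzero Killing field on any open set. If $f$ is a distribution supported in $M$ and $R_gf=0$, then $f=d_gv$ with $v$ supported in $M$. In particular, $R_g$ is s-injective.
\end{theorem}

In the next two theorems, $\cO$ is an open set of metrics, and $(g,\Gamma)\mapsto\Sigma_g(\Gamma)$ is a continuous map on $\cO\times\cU$ which is a regular family for each $g$. There is no topological assumption.

\begin{theorem}\label{t_st}\

(a) Let $g_0\in\cO$, and let $R_{g_0}$ be s-injective. There are a finite disjoint union $Z$ of finite dimensional balls parametrizing elements of $\cU$, an integer $m$, a constant $C$, and a neighborhood of $g_0$ such that, for $g_1,g_2$ in that neighborhood,
\begin{equation}\label{est}
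\|\psi^*g_2-g_1\|_{L^2(M_1)}\le C\|A_{g_2}-A_{g_1}\|_{C^m(Z)}+C\|g_2-g_1\|_{C^m(M_1\setminus M)}
\end{equation}
with some $C^3$ diffeomorphism $\psi$ equal to the identity outside $M$.

(b) The set of $g\in\cO$ for which $R_g$ is s-injective is open and dense in $\cO$.
\end{theorem}

\begin{theorem}\label{t_gl}
For $g$ in a residual subset of $\cO$ the following holds. Let $\tilde g$ be any metric equal to $g$ outside $M$, with any regular family over $\cU$. If $A_{\tilde g}=A_g$ on $\cU$, then $\tilde g=\psi^*g$ for a diffeomorphism $\psi$ equal to the identity outside $M$.
\end{theorem}

\noindent\textbf{Remark.} In Theorem~\ref{t_gl}, $\tilde g$ need not belong to $\cO$, and its minimal submanifolds are not assumed to be diffeomorphic to those of $g$.

\medskip
\noindent\textbf{Example.} Let $M\subset M_1$ be concentric geodesic balls in Euclidean space, in hyperbolic space, or in an open hemisphere. The totally geodesic $k$-discs that meet $M$ are strictly stable, and their conormals cover $T^*M$. The theorems apply with $\cU$ a neighborhood of the set of their boundaries and $\cO$ a neighborhood of the metric. By Theorem~\ref{t_an}, estimate \eqref{est} holds near the constant curvature metric itself.

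\section{Finite dimensional families}\label{s_ch}

Let $\Sigma$ be admissible, and let $\cL$ be its Jacobi operator. It is the Laplacian of the normal bundle plus a symmetric potential. Call a $2$-jet at $x$ of a normal field $u$ \emph{compatible} if it satisfies $\cL u(x)=0$. The following Runge type lemma replaces the absence of conjugate points. It fails for $k=1$.

\begin{lemma}\label{l_R}
Given compatible $2$-jets at finitely many distinct points $x_i\in\Sigma$, there is a Jacobi field on $\Sigma$ with those jets.
\end{lemma}

\begin{proof}
Extend $\Sigma$, its normal bundle and $\cL$ to a slightly larger compact connected manifold $\Sigma'$, on which the Dirichlet problem is still uniquely solvable. Let $\mu$ be a linear functional of the $2$-jets at the $x_i$ that annihilates all solutions on $\Sigma'$. View $\mu$ as a distribution, and solve $\cL w=\mu$, $w|_{\partial\Sigma'}=0$. By Green's formula, the normal derivative of $w$ also vanishes on $\partial\Sigma'$. Since $k\ge2$, the complement of the $x_i$ is connected, and $w$ vanishes there by unique continuation \cite{A}. As $\mu$ has order at most $2$, $w$ has order $0$. Thus $\mu(u)=\sum\langle w_i,\cL u(x_i)\rangle$ for some vectors $w_i$, and the lemma follows by duality.
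\end{proof}

A \emph{chart} is a smooth family $\Gamma_z\in\cU$, with $z$ in a neighborhood of the closure of a ball $Z\subset\R^N$ centered at $0$. We write $\Sigma_z$ for the corresponding submanifolds. Charts are always taken so small that they lie in a connected open subset of $\cU$ on which the branch through $\Sigma_0$ is defined. For $h\in T_zZ$, let $u_h$ be the normal velocity of $\Sigma_z$. It is a Jacobi field. The chart is \emph{ample} if, for each $z\in\bar Z$, the fields $u_h$ realize
\begin{itemize}
\item[(i)] every compatible $2$-jet at each point of $\Sigma_z$;
\item[(ii)] every pair of values at any two distinct points of $\Sigma_z$.
\end{itemize}
Set $W=\{(z,x);\ x\in\Sigma_z\}$, and define
\begin{equation}\label{e}
e_z:N^*\Sigma_z\to T_z^*Z,\qquad e_z(x,\zeta)h=\zeta(u_h(x)).
\end{equation}

\begin{lemma}\label{l_ch}\

(a) Every $\Gamma\in\cU$ is the center of an ample chart. It can be chosen to include any given finite dimensional space of infinitesimal variations of $\Gamma$.

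(b) In an ample chart, $e_z$ embeds $N^*\Sigma_z\setminus0$ in $T_z^*Z\setminus 0$. The map that sends $(z,x)\in W$ to the $2$-jet of $\Sigma_z$ at $x$ is a submersion to the manifold of $2$-jets of submanifolds with zero mean curvature. In particular, $(z,x)\mapsto x$ and $(z,x,\zeta)\mapsto(x,\zeta)$, where $\zeta\in N_x^*\Sigma_z\setminus0$, are submersions.

(c) Let $g$ be analytic. A nonzero covector over $\Mi$ that is conormal to a member of the family is also conormal to a member of an ample chart for which $W$ is analytic.
\end{lemma}

\begin{proof}
By transversality and nondegeneracy, each Jacobi field is the normal velocity produced by a variation of $\Gamma$ in $\partial M_1$. Lemma~\ref{l_R} and compactness give finitely many fields satisfying (i). They satisfy (ii) for pairs close to the diagonal, and finitely many more fields take care of the other pairs. Both conditions persist for small $z$. This proves (a).

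By (ii), $e_z$ is injective and nonzero off the zero section. Its differential sends $(\dot x,\dot\zeta)$ to the functional $h\mapsto\dot\zeta(u_h)+\zeta(\nabla_{\dot x}u_h)$, so it is injective by (i). By homogeneity, $e_z$ is an embedding. The rest of (b) restates (i), since compatibility is the linearization of the condition of zero mean curvature.

For (c), take an ample chart in which the covector is attained, and approximate its parametrization $\Gamma\times Z\to\partial M_1$ by an analytic map. By (b), the covector is still attained. So we may assume that $\partial\Sigma$ is analytic. Then $\Sigma$ is analytic up to the boundary \cite{Mo}, and continues to a slightly larger nondegenerate minimal submanifold $\Sigma'$ in an analytic extension of $M_1$. By the proof of Lemma~\ref{l_R}, there are Jacobi fields $u_1,\dots,u_N$ on $\Sigma'$ satisfying (i) and (ii) on $\Sigma$. The analytic implicit function theorem gives minimal normal graphs $u(\cdot,z)\in C^{2,\alpha}(\Sigma')$ with boundary values $\sum z_ju_j$, holomorphic in small complex $z$. Then $u$ also solves the analytic elliptic system obtained by adding the Laplacian in $(\operatorname{Re}z,\operatorname{Im}z)$ to the minimal surface system. By \cite{Mo}, it is jointly analytic in the interior of $\Sigma'$. For small real $z$, the intersections of the graphs with $M_1$ form the required chart.
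\end{proof}

On an ample chart, the Schwartz kernel of $R_g$ is a smooth density on $W$. Therefore $R_g$ acts on $\mathcal E'(\Mi)$, and is a Fourier integral operator with canonical relation
\begin{equation}\label{C}
\big\{(z,e_z(x,\zeta);x,\zeta);\ (x,\zeta)\in N^*\Sigma_z\setminus0\big\}.
\end{equation}
The first statement in Lemma~\ref{l_ch}(b) is the Bolker condition \cite{GS}. For hypersurfaces it is due to \cite{BLST}.

The branch through $\Sigma_0$ defines $\Sigma_z$, $A_g$ and $R_g$ on the same chart for nearby metrics of finite smoothness. For each $j$, if $l$ is large, then $\Sigma_z$ has a $C^j$ parametrization depending in a $C^j$ way on $(g,z)\in C^l\times \bar Z$. In particular, for each $m$ there is $m'$ such that, for $g$ and $g+f$ close in $C^{m'}$ to the original metric,
\begin{equation}\label{T}
\big\|A_{g+f}-A_g-\tfrac12R_gf\big\|_{C^m(Z)}\le C\|f\|_{C^{m'}}^2,\qquad \|R_gf\|_{C^m(Z)}\le C\|f\|_{C^m}.
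\end{equation}

\section{Injectivity of $R_g$ for analytic metrics}\label{s_an}

\subsection{An elliptic system}\label{s_sys}
The constructions in this subsection apply in the smooth category, and in the analytic one when $g$ and $W$ are analytic.

Fix an ample chart $Z$, a point $z_0\in Z$, and $(x_0,\zeta_0)\in N^*\Sigma_{z_0}\setminus0$ with $x_0\in\Mi$. Choose $n$ directions $h\in T_{z_0}Z$ as follows. For $n-k$ of them, the values $u_h(x_0)$ form a basis of the normal space. For the other $k$, we have $u_h(x_0)=0$, and the covectors $\zeta_0(\nabla u_h)$ form a basis of $T^*_{x_0}\Sigma_{z_0}$. Let $Z'$ be a small piece of the affine space through $z_0$ with these directions. We call $(z_0,Z')$ a \emph{slice} at $(x_0,\zeta_0)$.

Let $e'(x,\zeta)$ be the restriction of $e_{z_0}(x,\zeta)$ to $T_{z_0}Z'$, and set $\theta_0=e'(x_0,\zeta_0)$. Then $e'$ is injective on the fiber over $x_0$, and is a local diffeomorphism at $(x_0,\zeta_0)$. Hence $x_0$ has a neighborhood $U$ such that, on the part of $N^*\Sigma_{z_0}\setminus0$ over $U$,
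\begin{equation}\label{loc}
e'(x,\zeta)\neq0,\qquad\text{and}\qquad e'(x,\zeta)=\theta_0\ \text{ only for }\ (x,\zeta)=(x_0,\zeta_0).
\end{equation}
For a function $b$ on $W$, set
\[
T_b\phi(z)=\int_{\Sigma_z}b(z,x)\phi(x)\,d\sigma(x),\qquad z\in Z',\quad \phi\in\mathcal E'(U).
\]
Near $(z_0,\theta_0;x_0,\zeta_0)$, the canonical relation of $T_b$ is the graph of a canonical transformation. We use the following standard consequence.

\smallskip
\emph{The operator $T_1$ is microlocally invertible at this point, and $T_b=T_1P_b$ for a classical pseudodifferential operator $P_b$ of order $0$, unique microlocally. The principal symbol of $P_b$ at $(x,\xi)$ is $b(z,x)$, where $z\in Z'$ is determined by $(x,\xi)\in N^*\Sigma_z$.}
\smallskip

For the smooth case see \cite[Sections~25.2, 25.3]{H}. The analytic case is the theorem on quantized contact transformations \cite[Chapters~II, III]{SKK}. There $T_1$ is an isomorphism from germs of microfunctions at $(x_0,\zeta_0)$ to germs at $(z_0,\theta_0)$, and $P_b$ is an analytic pseudodifferential (microdifferential) operator. The germ of a distribution is zero exactly when the point is outside its analytic wave front set $\WF$. For the injectivity of $T_1$, see also \cite{MST,HS}.

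Applying this to the components of $f$, we get microlocally
\begin{equation}\label{P}
(R_gf)|_{Z'}=T_1Pf,\qquad \sigma_0(P)(x,\xi)F=\tr_{T_x\Sigma_z}F.
\end{equation}

\begin{lemma}\label{l_ell}
There are finitely many slices $(z_j,Z_j')$ at $(x_0,\zeta_0)$ such that the corresponding operators $P_j$ satisfy
\begin{equation}\label{par}
\Id=G\delta_g+\sum_jG_jP_j
\end{equation}
microlocally near $(x_0,\zeta_0)$, with pseudodifferential operators $G$ of order $-1$ and $G_j$ of order at most $1$. In the analytic case these operators are analytic.
\end{lemma}

\begin{proof}
We find a system, made of $\delta_g$ and linear combinations of the $P_j$, whose principal symbols have no common kernel at $(x_0,\zeta_0)$. After reducing each row to order $0$, a left parametrix gives \eqref{par}. The kernel of the symbol of $\delta_g$ consists of the tensors $F$ with $F(\zeta_0^\sharp,\cdot)=0$. We regard them as quadratic forms on $\zeta_0^\perp$.

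Let $k\le n-2$. By Lemma~\ref{l_ch}(b), every $k$-plane in $\zeta_0^\perp$ close to $T_{x_0}\Sigma_{z_0}$ is tangent to some $\Sigma_z$. If $F$ has trace zero on these planes, then by analyticity it has trace zero on all $k$-planes in $\zeta_0^\perp$. Any two unit vectors in $\zeta_0^\perp$ are orthogonal to a common $(k-1)$-plane there. So $F$ is constant on unit vectors, and therefore zero. Finitely many planes suffice, which proves the lemma in this case.

Let $k=n-1$. Now $T_x\Sigma_z=\xi^\perp$ in \eqref{P}. Thus all the operators $P$ have the same principal symbol on a whole conic neighborhood of $(x_0,\zeta_0)$, and their differences have order $-1$. We compute the symbol of such a difference.

Choose coordinates $(x',x^n)$ with $x_0=0$, $g_{ij}(0)=\delta_{ij}$ and, after scaling, $\zeta_0=dx^n$. Greek indices run from $1$ to $n-1$. For a slice centered at $z_j$, write $\Sigma_z$ as $x^n=H(x',z)$, so that $H=0$ and $H_\alpha:=\partial_\alpha H=0$ at $(0,z_j)$. Use $(x',z)$ as coordinates on $W$, and write $d\sigma=J\,dx'$. The integral of $\partial_\alpha\big(Jb\,\phi(x',H)\big)$ is zero, and so
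\[
T_{bH_\alpha}\partial_n=-T_b\partial_\alpha-T_{J^{-1}\partial_\alpha(Jb)}.
\]
Therefore
\[
P_{bH_\alpha}=-\big(P_b\partial_\alpha+P_{J^{-1}\partial_\alpha(Jb)}\big)\partial_n^{-1}.
\]
Let $[Q]$ denote the value at $(0,\zeta_0)$ of the term of order $-1$ in the left symbol of $Q$. The full left symbol of $P_b\partial_\alpha\partial_n^{-1}$ has the factor $\xi_\alpha$, which vanishes at $\zeta_0$. Hence
\begin{equation}\label{sub}
[P_{bH_\alpha}]=\mathrm i\,J^{-1}\partial_\alpha(Jb)\big|_{(0,z_j)}.
\end{equation}

Let $F$ be a constant tensor with $F_{in}=0$. Its trace on the hyperplane $dx^n=p\cdot dx'$ at $x$ is a function $w(x,p)$ that does not depend on the slice, and
\[
w(0,p)=\tr F-\frac{F_{\alpha\beta}p_\alpha p_\beta}{1+|p|^2}.
\]
Write $w(x,p)=w(x,0)+w_\alpha(x,p)p_\alpha$, where $w_\alpha=\int_0^1(\partial_{p_\alpha}w)(x,sp)\,ds$. Then $w_\alpha(0,p)=-F_{\alpha\beta}p_\beta+O(|p|^2)$. The scalar operator $PF:\phi\mapsto P(F\phi)$ equals
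\[
w(x,0)+\sum_\alpha P_{w_\alpha(x,\nabla H)H_\alpha}.
\]
Since $w_\alpha(0,0)=0$, formula \eqref{sub} gives
\begin{equation}\label{key}
[PF]=\mathrm i\,(\partial_{x^\alpha}w_\alpha)(0,0)-\mathrm i\,F_{\alpha\beta}\,\partial_\alpha\partial_\beta H(0,z_j).
\end{equation}
The first term is the same for all slices. By Lemma~\ref{l_ch}(b), we can choose $z_1,\dots,z_q$ with $(x_0,\zeta_0)\in N^*\Sigma_{z_j}$ so that the differences
\[
D_j=\nabla^2H(0,z_j)-\nabla^2H(0,z_0)
\]
span the trace-free symmetric matrices. By \eqref{key}, the principal symbol of $P_j-P_0$ sends $F$ to $-\mathrm i\tr(FD_j)$. That of $P_0$ sends $F$ to $\tr F$. If all of these vanish, then $F=0$.
\end{proof}

\subsection{Analytic regularity}

\begin{proposition}\label{p_wf}
Let $g$ be analytic, and let $Z$ be an ample chart with $W$ analytic. Let $f\in\mathcal E'(\Mi)$ satisfy $R_gf=0$ on $Z$. Suppose that $f^s=f-d_gv$ satisfies $\delta_gf^s=0$, where $v\in\mathcal D'(\Mi)$. Then $\WF(f^s)\cap N^*\Sigma_z=\emptyset$ for each $z\in Z$.
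\end{proposition}

\begin{proof}
Let $(z_0,Z')$ be a slice at a covector $(x_0,\zeta_0)$. Take $\chi\in C_0^\infty(U)$ equal to $1$ near $x_0$, and set $f_0=\chi f-d_g(\chi v)$. Then $f_0=f^s$ near $x_0$, and
\[
R_gf_0=R_g(\chi f)=-R_g\big((1-\chi)f\big)\quad\text{on }Z.
\]
Apply \cite[Theorem~8.5.5]{H} to the last two expressions. By \eqref{C} and the injectivity of $e_{z_0}$, every covector of $\WF(R_gf_0)$ over $z_0$ has the form $e_{z_0}(x,\zeta)$ with $x\in\supp\chi\cap\supp(1-\chi)$. In particular, $x\in U$ and $x\ne x_0$. By \eqref{loc} and \cite[Theorem~8.5.1]{H}, the restriction of $R_gf_0$ to $Z'$ is defined near $z_0$, and $(z_0,\theta_0)$ is not in its analytic wave front set. By \eqref{P}, the germ of $Pf^s$ at $(x_0,\zeta_0)$ is zero.

This holds for every slice at $(x_0,\zeta_0)$. By \eqref{par}, the germ of $f^s$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_an}]
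Solve the elliptic Dirichlet problem $\delta_gd_gv=\delta_gf$, $v|_{\partial M_1}=0$, and set $f^s=f-d_gv$. By Lemma~\ref{l_ch}(c) and Proposition~\ref{p_wf}, $f^s$ is analytic near $M$. In $\Mi\setminus M$, the field $v$ is analytic by ellipticity, and $f^s=-d_gv$. So $f^s$ is analytic in $\Mi$.

We continue the solution $w=-v$ of $d_gw=f^s$ from a component of the collar, as Nomizu \cite{N} did for Killing fields. Let $\omega$ be the skew part of $\nabla w$. Then $\nabla w=f^s+\omega$, and the Ricci identity expresses $\nabla\omega$ linearly through $w$ and $\nabla f^s$. Thus $(w,\omega,1)$ is parallel for an analytic connection. A local parallel section extends to a coordinate ball by radial transport, and it stays parallel by analyticity. Hence $w$ continues along every path in $\Mi$ as a solution of $d_gw=f^s$.

Under the first assumption of the theorem, the collar is connected and every loop can be deformed into it. So $w$ is single valued and equals $-v$ on the collar. Under the second assumption the same is true, because two local solutions differ by a Killing field. Therefore $f=d_g(v+w)$, and $v+w$ is supported in $M$. If $f\in L^2$, then $v+w\in H^1$ by ellipticity.
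\end{proof}

\section{The smooth parametrix and stability}\label{s_st}

Fix a smooth metric $g_0$ with a regular family. We need a gauge condition that leaves the collar untouched. Let $B_g=(\delta_gd_g)^{-1}\delta_g$, with Dirichlet conditions on $\partial M_1$. Let $E$ be Seeley's extension operator from the closed collar to $M_1$ \cite{Se}. It is bounded on the Sobolev and H\"older spaces of nonnegative order. Set
\[
\Pi v=v-E(v|_{M_1\setminus M}),\qquad S=\Pi B_{g_0}.
\]
Then $S$ gains one derivative, $Sf$ is supported in $M$, and $Sd_{g_0}v=v$ if $v$ is supported in $M$.

\begin{proposition}\label{p_lin}
There are a finite union $Z$ of ample charts, integers $m,l$, and a bounded linear map $\kappa:L^2(M_1)\to\R^r$ such that
\begin{equation}\label{lin}
\|f\|_{L^2}\le C\big(\|R_gf\|_{H^m(Z)}+\|Sf\|_{H^1}+|\kappa f|\big)
\end{equation}
for all $f\in L^2$ supported in $M$, uniformly for smooth $g$ close to $g_0$ in $C^l$. If $R_{g_0}$ is s-injective, one can take $\kappa=0$.
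\end{proposition}

\begin{proof}
Set $v=B_gf$ and $f^s=f-d_gv$. By duality, $\|v\|_{L^2}\le C\|f\|_{H^{-1}}$.

Let first $g=g_0$. Fix a covector $(x_0,\zeta_0)$ over $M$, an ample chart in which it is attained, and a slice. Define $\chi$ and $f_0$ as in the proof of Proposition~\ref{p_wf}. Since $e_{z_0}$ is injective, there is a pseudodifferential cutoff $Q$ on the chart which is microlocally the identity near $e_{z_0}(N^*_{x_0}\Sigma_{z_0}\setminus0)$, and for which $QR_g(1-\chi)$ is smoothing. Then, up to a smoothing operator applied to $f$,
\[
R_gf_0=QR_gf+(1-Q)R_g(\chi f).
\]
By \eqref{loc}, the operator $f\mapsto\big((1-Q)R_g(\chi f)\big)|_{Z'}$ is microlocally smoothing near $(z_0,\theta_0)$. So \eqref{P} gives
\[
Pf^s=T_1^{-1}\big((QR_gf)|_{Z'}\big)
\]
microlocally near $(x_0,\zeta_0)$, modulo smoothing operators applied to $f$ and $v$. Insert this in \eqref{par}, use the trace theorem, and cover the cosphere bundle over $M$ by finitely many such neighborhoods. For $m$ large we get
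\begin{equation}\label{fs}
\|f^s\|_{L^2}\le C\big(\|R_gf\|_{H^m(Z)}+\|f\|_{H^{-1}}\big),
\end{equation}
at first with the left side taken over a neighborhood of $M$. Outside that neighborhood, $\|f^s\|_{L^2}\le C\|v\|_{L^2(M_1)}$, because $\delta_gd_gv=0$ in the collar and $v|_{\partial M_1}=0$. So \eqref{fs} holds on $M_1$.

The same charts, slices and cutoffs work for $g$ near $g_0$. Indeed, ampleness, the graph property, the separation of wave front sets and the ellipticity in Lemma~\ref{l_ell} are open conditions. When $k=n-1$, the principal symbols of the $P_j$ coincide for every $g$, so the differences still have order $-1$. The estimate needs parametrices only to finite order, and thus involves finitely many derivatives of $g$. Hence \eqref{fs} is uniform in a $C^l$ neighborhood of $g_0$, for $l$ large.

In the collar, $d_gv=-f^s$, and Korn's inequality gives $\|v\|_{H^1(M_1\setminus M)}\le C\|f^s\|_{L^2}$. Now
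\[
v=Sf+\Pi(B_g-B_{g_0})f+E(v|_{M_1\setminus M}),
\]
and $B_g-B_{g_0}:L^2\to H^1$ has small norm. Since $f=f^s+d_gv$, we obtain
\begin{equation}\label{apr}
\|f\|_{L^2}\le C\big(\|R_gf\|_{H^m(Z)}+\|Sf\|_{H^1}+\|f\|_{H^{-1}}\big).
\end{equation}
The inclusion $L^2\subset H^{-1}$ is compact, so it is a norm limit of finite rank operators. This gives \eqref{lin}.

Assume that $R_{g_0}$ is s-injective. By \eqref{apr}, the tensors $f$ supported in $M$ with $Sf=0$ and $R_{g_0}f=0$ on $Z$ form a finite dimensional space. If such an $f$ has $R_{g_0}f=0$ on all ample charts, then $f=d_{g_0}v$ with $v=Sf=0$. So we can add finitely many charts to $Z$ to make this space zero. If \eqref{lin} with $\kappa=0$ fails in every neighborhood of $g_0$, there are $g_j\to g_0$ and $\|f_j\|_{L^2}=1$ with $\|R_{g_j}f_j\|_{H^m}+\|Sf_j\|_{H^1}\to0$. A weak limit $f$ of the $f_j$ belongs to the space above, and it is nonzero by \eqref{apr}. This is a contradiction.
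\end{proof}

\begin{lemma}\label{l_g}
Fix $l\ge2$. For every smooth $g$ close enough to $g_0$, there is a $C^{l+1}$ diffeomorphism $\psi$, equal to the identity outside $M$, such that $\hat g=\psi^*g$ satisfies $S(\hat g-g_0)=0$. As $g\to g_0$, we have $\psi\to\Id$ in $C^{l+1}$ and $\hat g\to g_0$ in $C^l$.
\end{lemma}

\begin{proof}
Let $\mathcal X$ be the space of $C^{l+1,\alpha}$ vector fields supported in $M$, and let $\psi_v(x)=\exp^{g_0}_xv(x)$. By the Schauder estimates, $(v,g)\mapsto S(\psi_v^*g-g_0)$ is a $C^1$ map from a neighborhood of $(0,g_0)$ in $\mathcal X\times C^{l+3}$ to $\mathcal X$. Its derivative in $v$ at that point is $2\,\Id$. Apply the implicit function theorem.
\end{proof}

Note that $\hat g=g$ outside $M$, and that $A_{\hat g}=A_g$ on the charts.

\begin{proposition}\label{p_nl}
Let $Z,m,\kappa$ be as in Proposition~\ref{p_lin}, and let $l$ be large enough. For $g_1,g_2$ near $g_0$, the tensor $f=\hat g_2-\hat g_1$ satisfies
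\begin{equation}\label{nl}
\|f\|_{L^2}\le C\big(\|A_{g_2}-A_{g_1}\|_{C^m(Z)}+\|g_2-g_1\|_{C^m(M_1\setminus M)}+|\kappa f|\big).
\end{equation}
\end{proposition}

\begin{proof}
For $f\in C^m$, estimate \eqref{lin} extends to $C^l$ metrics by approximation. Apply it with the metric $\hat g_1$ to $f-E(f|_{M_1\setminus M})$. Since $Sf=0$, we get
\[
\|f\|_{L^2}\le C\big(\|R_{\hat g_1}f\|_{C^m(Z)}+\|f\|_{C^m(M_1\setminus M)}+|\kappa f|\big).
\]
As $f$ is bounded in $C^l$ with $l$ large, interpolation gives $\|f\|^2_{C^{m'}}\le C\|f\|_{L^2}^{3/2}$. Thus by \eqref{T},
\begin{equation}\label{rem}
\big\|A_{g_2}-A_{g_1}-\tfrac12R_{\hat g_1}f\big\|_{C^m(Z)}\le C\|f\|_{L^2}^{3/2}.
\end{equation}
This error is absorbed by $\|f\|_{L^2}$ in a small neighborhood of $g_0$.
\end{proof}

We will use twice the map
\[
I_g=\big(\Scal_g,\Delta_g\Scal_g,\dots,\Delta_g^n\Scal_g\big):M_1\to\R^{n+1}.
\]
Its $1$-jet at an interior point $p$ can be moved in every direction by conformal changes supported near $p$. Indeed, in normal coordinates at $p$, the conformal variations $|x|^{2j+2}$ and $x^i|x|^{2j+2}$ change the value and the $i$-th derivative of $\Delta_g^j\Scal_g$, respectively. They do not change those components of the $1$-jet that involve fewer derivatives of $g$. So the linearized map is triangular and onto.

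\begin{proof}[Proof of Theorem~\ref{t_st}]
Part (a) is \eqref{nl} with $\kappa=0$ and $\psi=\psi_2\circ\psi_1^{-1}$, where $\hat g_i=\psi_i^*g_i$.

For openness in (b), let $R_{g_0}$ be s-injective, let $g$ be near $g_0$, and let $R_gf=0$ with $f\in L^2$ supported in $M$. The operator $Sd_g$ is close to the identity on $H^1$ fields supported in $M$. So there is such a field $v$ with $S(f-d_gv)=0$, and \eqref{lin} gives $f=d_gv$.

The metrics for which $I_g$ has rank $n$ at a fixed point $p$ form an open dense set. Hence the analytic ones among them are dense. For such a metric, Killing fields near $p$ vanish, because they annihilate $I_g$. A Killing field on any connected open set continues along a path to $p$, so it vanishes too. Theorem~\ref{t_an} now proves density.
\end{proof}

\section{Generic global uniqueness}\label{s_glob}

Call a metric $\tilde g$ with a regular family $\tilde\Sigma(\Gamma)$ a \emph{competitor} of $g\in\cO$ if it satisfies the hypotheses of Theorem~\ref{t_gl}. A tilde marks the objects related to it.

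Formula \eqref{e} defines $e(x,\zeta)$ as a functional on the space of all infinitesimal variations of $\Gamma$. Let $V(\Gamma)$ be the set of these functionals, for $(x,\zeta)\in N^*\Sigma_g(\Gamma)$. This is a version of the Poisson embedding of \cite{LLS}. If $x\in\Gamma$, then $e(x,\zeta)$ only evaluates the variation at $x$, so it equals $\tilde e(x,\tilde\zeta)$ for some $\tilde\zeta$.

\begin{proposition}\label{p_B}
For $g$ in a residual subset of $\cO$, every competitor satisfies $V(\Gamma)\subset\tilde V(\Gamma)$ for all $\Gamma\in\cU$.
\end{proposition}

\begin{proof}
Call $g$ \emph{bad} if the conclusion fails.

\emph{Step 1: localization.} Let $g_0$ be bad, with a competitor $\tilde g_0$ and a functional $e(x,\zeta)\notin\tilde V(\Gamma)$. Then $x\in\Mi$ and $\zeta\ne0$. Take a chart $Z_0$ centered at $\Gamma$, ample for both metrics. At most one $\tilde e(\tilde x,\tilde\zeta)$ agrees with $e(x,\zeta)$ on $T_0Z_0$. After adding one more variation to the chart, none does.

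Apply section~\ref{s_st} at $\tilde g_0$. We get charts $Z=Z_1\cup\dots\cup Z_N$, an integer $m$, and a map $\kappa$ with values in $\R^r$. For metrics near $\tilde g_0$, define $\tilde A$ and $\tilde R$ on $Z_0\cup Z$ by the branches through the central submanifolds $\tilde\Sigma_0,\dots,\tilde\Sigma_N$ of these charts. Fix $l$ large in terms of $m$. Choose a small ball $\Theta\subset T^*Z_0\setminus0$ around $(0,e_0(x,\zeta))$, and neighborhoods $\cO_0\subset\cO$ of $g_0$ and $\tilde\cO_0$ of $\tilde g_0$, so that:
\begin{itemize}
\item \eqref{nl} holds on $\tilde\cO_0$, and so does \eqref{rem}, with $Z_0$ included;
\item for the metrics $\hat g$ that Lemma~\ref{l_g} associates to $\tilde\cO_0$, the images of the maps $\tilde e_z$ stay at a fixed positive distance from $\Theta$;
\item for each $g\in\cO_0$, the chart $Z_0$ is ample, and $\Theta$ contains some $(0,e_0(x',\zeta'))$ with $x'\in\Mi$.
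\end{itemize}
Let $\mathcal B$ be the set of $g\in\cO_0$ for which there is $\tilde g\in\tilde\cO_0$ with $\tilde g=g$ outside $M$ and $\tilde A_{\tilde g}=A_g$ on $Z_0\cup Z$.

Countably many such sets $\mathcal B$ cover all bad metrics. To see this, attach to each bad metric one tuple $(g_0,\tilde g_0,\tilde\Sigma_0,\dots,\tilde\Sigma_N)$ as above. Suppose that the tuple of another bad metric is close enough to this one. Then the family of its competitor meets each of our branches. By local uniqueness and continuity, it agrees with each branch on the connected domain of that branch, and in particular on $Z_i$. So the second metric belongs to $\mathcal B$. The space of tuples is second countable, and the claim follows from the Lindel\"of property.

It remains to show that $\mathcal B$ is nowhere dense. Suppose that $g\in\cO_0$ is an interior point of its closure.

\emph{Step 2: a linear inequality.} Let $D=4r+1$. We claim that every $D$-dimensional space $\mathcal F$ of smooth symmetric tensors contains $f\ne0$ such that
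\begin{equation}\label{dual}
\Big|\int_{Z_0}\phi\,R_gf\,dz\Big|\le C\|f\|_{C^m}\sup_{\hat g}\big\|\tilde R_{\hat g}^*\phi\big\|_{L^2},\qquad\phi\in C_0^\infty(Z_0).
\end{equation}
Here $\hat g$ ranges over the metrics in Step 1, and $C$ does not depend on $\mathcal F$.

Fix a Euclidean norm $|\cdot|$ on $\mathcal F$, and consider the points $t$ of a lattice of mesh $\eps$ with $|t|\le\eps^{1/2}$. For each of them choose $g_t\in\mathcal B$ with $\|g_t-g-t\|_{C^l}\le\eps^2$. Let $\tilde g_t\in\tilde\cO_0$ correspond to $g_t$, and let $\hat g_t$ be obtained from $\tilde g_t$ by Lemma~\ref{l_g}. There are at least $c\eps^{-D/2}$ lattice points, while the bounded set of values $\kappa\hat g_t$ is covered by $C\eps^{-2r}$ sets of diameter $\eps^2$. So for small $\eps$ there are $t\ne t'$ such that $\tilde f=\hat g_t-\hat g_{t'}$ satisfies $|\kappa\tilde f|\le\eps^2$.

Set $\tau=|t-t'|$, so that $\eps\le\tau\le2\eps^{1/2}$. As $\eps\to0$,
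\[
A_{g_t}-A_{g_{t'}}=\tfrac12R_g(t-t')+o(\tau)\quad\text{in }C^m(Z_0\cup Z).
\]
The left side equals $\tilde A_{\tilde g_t}-\tilde A_{\tilde g_{t'}}$. Also $\tilde g_t-\tilde g_{t'}=t-t'+o(\tau)$ in $C^m(M_1\setminus M)$. So \eqref{nl} gives
\[
\|\tilde f\|_{L^2}\le C\|t-t'\|_{C^m}+o(\tau).
\]
Then \eqref{rem} gives $R_g(t-t')=\tilde R_{\hat g_{t'}}\tilde f+o(\tau)$ on $Z_0$. Pair this with $\phi$, divide by $\tau$, and let $f$ be a limit point of $(t-t')/\tau$. This proves \eqref{dual}.

\emph{Step 3: oscillating test functions.} Choose $z_j\in Z_0$ and $(p_j,\zeta_j)\in N^*\Sigma_{z_j}$, $1\le j\le D$, such that $p_j\in\Mi$, $(z_j,e_{z_j}(p_j,\zeta_j))\in\Theta$, and $p_i\notin\Sigma_{z_j}$ for $i\ne j$. Such points are obtained by moving $z$ slightly along a direction $h$ with $u_h(x')\ne0$.

The set $Y_j=\{z;\ p_j\in\Sigma_z\}$ is a submanifold, and $e_{z_j}(p_j,\zeta_j)$ is conormal to it. Let $\vartheta_j$ be a smooth real function near $z_j$ that vanishes on $Y_j$ and has this differential at $z_j$. Take a cutoff $\chi_j\ge0$ with $\chi_j(z_j)>0$. Make its support so small that on it $(z,d\vartheta_j)\in\Theta$, and $\Sigma_z$ stays away from the $p_i$ with $i\ne j$. Let $\rho\ge0$ be a cutoff on $\R^n$ with small support and $\rho(0)>0$. In coordinates near $p_j$, set
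\[
f_j=\rho\big(\lambda(x-p_j)\big)\,g,\qquad\phi_j=\chi_j\cos(\lambda\vartheta_j),\qquad\lambda\gg1.
\]
Then $\phi_jR_gf_i=0$ for $i\ne j$. The function $\chi_jR_gf_j$ is nonnegative, and $|\lambda\vartheta_j|\le1$ on its support if $\supp\rho$ is small enough. Since $W\to M_1$ is a submersion,
\[
\int\phi_jR_gf_j\,dz\ge c\lambda^{-n}.
\]

On the other hand, the values of $\tilde R_{\hat g}^*\phi_j$ are integrals over the fibers of $\tilde W\to M_1$. These fibers have no boundary, by transversality. The phase $\vartheta_j$ has no critical points on them over $\supp\chi_j$, since $\Theta$ is separated from the images of the $\tilde e_z$. Integration by parts gives
\[
\|\tilde R^*_{\hat g}\phi_j\|_{L^2}\le C\lambda^{-m-n-1}.
\]
This is uniform in $\hat g$, because those metrics are bounded in $C^l$ with $l$ large.

Apply \eqref{dual} to the span of the $f_j$. Normalize the resulting $f=\sum c_jf_j$ by $\max|c_j|=1$, and take $\phi=\phi_j$ with $|c_j|=1$. Since $\|f\|_{C^m}\le C\lambda^m$, we get $c\lambda^{-n}\le C\lambda^{-n-1}$. This is false for large $\lambda$.
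\end{proof}

\begin{proposition}\label{p_iso}
Suppose that a competitor satisfies $V(\Gamma)\subset\tilde V(\Gamma)$ for all $\Gamma\in\cU$. Then for each $\Gamma$ there is an isometry from a neighborhood of $\Sigma_g(\Gamma)$ in $(M_1,g)$ onto a neighborhood of $\tilde\Sigma(\Gamma)$ in $(M_1,\tilde g)$, which fixes the points of $\partial M_1$.
\end{proposition}

\begin{proof}
Take a chart $Z$ centered at $\Gamma$, ample for both metrics.

\emph{Step 1: a conformal map on each submanifold.} The inclusion defines a map $\tilde e^{-1}\circ e$ from $N^*\Sigma_z\setminus0$ to $N^*\tilde\Sigma_z\setminus0$. By Lemma~\ref{l_ch}(b), it is an injective immersion, depending smoothly on $z$. By Lemma~\ref{l_R}, nonzero functionals $\tilde e$ based at distinct points are linearly independent. Since $e(x,\zeta)$ is linear in $\zeta$, our map therefore sends each fiber linearly onto a single fiber. So it is a bundle isomorphism over an injective immersion $\psi_z:\Sigma_z\to\tilde\Sigma_z$. The map $\psi_z$ is the identity on $\Gamma_z$. Both manifolds are compact and connected, so $\psi_z$ is a diffeomorphism.

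The dual bundle isomorphism takes $u_h$ to $\tilde u_h$. The Hessians of the fields $u_h$ with zero $1$-jet at $x$ are exactly the trace-free ones, and the same is true for $\tilde u_h$. Hence $\psi_z$ is conformal.

\emph{Step 2: $\psi_z(x)$ does not depend on $z$.} The vectors tangent to the fibers of $W\to M_1$ are the pairs $(h,0)$ with $u_h(x)=0$. For them $\tilde u_h(\psi_z(x))=0$, so the map $(z,x)\mapsto(z,\psi_z(x))$ sends $(h,0)$ to $(h,\beta(h))$ with $\beta(h)$ tangent to $\tilde\Sigma_z$. We show that $\beta=0$.

Given a local conormal field $\zeta(z,x)$, consider the $1$-form $\omega=e_z(x,\zeta)\,dz$ on $W$. Writing $\Sigma_z$ as a graph, we find
\[
d\omega\big((h,a),(h',a')\big)=\zeta\big(\nabla_au_{h'}-\nabla_{a'}u_h\big)
\]
whenever $u_h(x)=u_{h'}(x)=0$ and $a,a'\in T_x\Sigma_z$. By the definition of $\psi_z$, the form $\omega$ is the pull-back of a form of the same kind on $\tilde W$. Taking $a=a'=0$, we get
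\begin{equation}\label{sym}
\nabla_{\beta(h)}\tilde u_{h'}=\nabla_{\beta(h')}\tilde u_h.
\end{equation}
Here $\nabla\tilde u_h$ and $\nabla\tilde u_{h'}$ can be any linear maps from the tangent space to the normal space. In particular, $\beta(h)=0$ if $\nabla\tilde u_h=0$. If $k\le n-2$, take these maps of rank one with different images. Then both sides of \eqref{sym} vanish, and it follows that $\beta=0$. This is the argument behind B\"acklund's theorem on contact transformations.

Let $k=n-1$. Identify $\tilde\Sigma_z$ with $\Sigma_z$ by $\psi_z$, and regard $u=u_h$ locally as a scalar function. Move a point $x$ with normal velocity $u$ while $z$ moves in the direction $h$. Then $\psi_z(x)$ moves with normal velocity $\tilde u_h$ and with some tangential velocity $Y$. The vector $Y(x)$ is linear in $h$, it equals $\beta(h)$ if $u(x)=0$, and it vanishes if the $1$-jet of $u$ at $x$ does. Hence
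\[
Y=b\nabla u+cu,
\]
where the endomorphism $b$ and the vector field $c$ are smooth and independent of $h$. By \eqref{sym}, $b$ is symmetric.

The two induced metrics remain conformal during this motion. The normal velocities contribute to their variations only multiples of $u$. So at every interior zero of $u$,
\begin{equation}\label{ck}
\text{the symmetric part of $\nabla Y$ is a multiple of the identity.}
\end{equation}
Choose $u$ with zero $1$-jet at $x$ and an arbitrary trace-free Hessian $K$. Then $bK+Kb$ is scalar. In an eigenbasis of $b$, off-diagonal $K$ give $b_i+b_j=0$ for $i\ne j$. If $k\ge3$, then $b=0$.

If $k=2$, then $b$ is trace-free. In an isothermal coordinate $w$, the $\partial_w$ component of $Y$ is $b_0u_w+c_0u$, where $b_0$ represents $b$. At a zero of $u$ we have $u_{w\bar w}=0$, and \eqref{ck} becomes $(\partial_{\bar w}b_0)u_w+c_0\overline{u_w}=0$. Since $u_w\in\mathbf C$ is arbitrary, $b_0$ is holomorphic. On $\Gamma_z$ we have $\beta=0$, because $\psi_z(x)=x$ for all $z$ with $x\in\Gamma_z$. So $b$ vanishes on the boundary, and therefore everywhere. Thus $\beta=0$ in all cases.

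\emph{Step 3: the isometry.} By Step 2, near each point of $\{0\}\times\Sigma_0$ we have $\psi_z(x)=\Psi(x)$ for a unique germ of a map $\Psi$. It is a local diffeomorphism, because $\tilde W\to M_1$ is a submersion. These germs fit together to a diffeomorphism between connected neighborhoods of $\Sigma_0$ and $\tilde\Sigma_0$, which fixes boundary points.

At each point near $\Sigma_0$, the metrics $g$ and $\Psi^*\tilde g$ are conformal on an open set of $k$-planes, hence on all of them by analyticity. Since $k\ge2$, we get $\Psi^*\tilde g=e^{2\varphi}g$. The $\Sigma_z$ are minimal for both metrics, so $\nabla\varphi$ is tangent to them. It thus lies in an open set of $k$-planes, and so it is zero. Finally, $A_{\tilde g}(\Gamma)=e^{k\varphi}A_g(\Gamma)$ gives $\varphi=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t_gl}]
A generic metric has no isometries between open subsets other than the identity; compare Sunada \cite{Su}. Indeed, let $p\in\Mi$, and let $K$ be a compact set not containing $p$. The condition $I_g(p)\notin I_g(K)$ is open. It is dense, because $I_g(K)$ has measure zero in $\R^{n+1}$, and $I_g(p)$ can be moved freely without changing $g$ near $K$. Impose it for a countable dense set of points $p$, and for a sequence of sets $K$ exhausting $M_1\setminus\{p\}$. Then a local isometry fixes a dense subset of its domain, so it is the identity.

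Let $g$ have this property and the one in Proposition~\ref{p_B}, and let $\tilde g$ be a competitor. The inverses of the maps in Proposition~\ref{p_iso} are local isometries from $(M_1,\tilde g)$ to $(M_1,g)$. Their domains cover $M$, since the family of $\tilde g$ is regular. The identity map of $M_1\setminus M$ is another such isometry. By the first paragraph, any two of them agree on their common domain.

They therefore define a local isometry $\psi:(M_1,\tilde g)\to(M_1,g)$, which is the identity outside $M$ and maps interior points to interior points. It is a covering map, and a boundary point has only one preimage. Hence $\psi$ is a diffeomorphism, and $\tilde g=\psi^*g$.
\end{proof}

\end{document}
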